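# An SU(3) Floer homology for integral homology spheres

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Taubes [T] identified twice the Casson invariant of an integral homology 3-sphere $X$ with a signed count of perturbed flat irreducible $SU(2)$-connections. Floer [F] made these connections the generators of a chain complex, so that the count became the Euler characteristic of a homology group $I_*(X)$. For $SU(3)$ only the first step has been taken. Casson invariants for $SU(3)$ were defined by Boden-Herald [BH], Cappell-Lee-Miller [CLM] and Boden-Herald-Kirk [BHK], and for $SU(n)$ by Bai-Zhang [BZ]. The problem of finding a Floer theory is raised in [BH]. In [CLM] it is suggested, more precisely, that there is one with Euler characteristic $8\Lambda_{SU(3)}(X)$.

In this paper we construct such a theory. It assigns to every oriented integral homology sphere $X$ a finite dimensional, $\mathbb Z/12$-graded vector space $HF_{SU(3)}(X)$ over $\mathbb Z/2$, with the following properties.

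1. It is a topological invariant (Theorem 5.2), and its Euler characteristic is $8\Lambda_{SU(3)}(X)$ (Theorem 5.4).
2. Reversing the orientation replaces it by its dual (Proposition 5.5).
3. Its dimension is at least that of $I_*(X;\mathbb Z/2)$, and it vanishes if $\pi_1(X)$ has no nontrivial $SU(3)$-representation (Proposition 5.6).

Higher rank instanton homology was defined by Kronheimer-Mrowka [KM] for bundles without reducible flat connections, and has been developed in that setting in [CDX] and [DIS]. As noted in [CDX], this does not cover homology spheres. The closest work on reducibles concerns $SU(2)$ on rational homology spheres. There Miller Eismeier [M] constructed continuation maps that run in one direction between chambers of perturbations, and Daemi-Miller Eismeier [DM] proved a wall-crossing exact triangle. (For Seiberg-Witten theory see [MW].) These results are the models for Proposition 4.5 and Theorem 4.7 below. In their setting the flat reducibles are fixed by the homology of $X$. Here they carry a whole Floer theory of their own, and are born and die as the perturbation varies. Our maps $\delta,\delta'$ are analogues of those in [Fr] and [D].

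We now recall the invariant $\Lambda_{SU(3)}$. An irreducible critical point $B$ of the perturbed Chern-Simons functional has a Morse index $i(B)$. A reducible one, $\alpha$, has a tangential index $g(\alpha)$ and a complex normal index $n(\alpha)$. The reducibles generate a complex $(FC_*,d)$, graded by $g$ mod 8, which computes $I_*(X;\mathbb Z/2)$. Let $b_p$ be the rank of $d:FC_{p+1}\to FC_p$. Then

$$\Lambda_{SU(3)}(X)=\sum_B(-1)^{i(B)}-\sum_\alpha(-1)^{g(\alpha)}\Big[n(\alpha)-\tfrac14 g(\alpha)+\tfrac58\Big]+\tfrac14\sum_{p=0}^7(-1)^pb_p. \tag{1.1}$$

One sign needs comment. The three sums are the terms $\Lambda'$, $\Lambda''$ and $\mathrm{Floer}$ of [CLM, (1.3)], which are combined there as $\Lambda'+(\Lambda''-\frac14\mathrm{Floer})$. With the spectral flow convention stated there, the sign before the bracket must be a minus. Otherwise the two jumps described in Lemma 3.2 add instead of cancelling. By $\Lambda_{SU(3)}$ we mean (1.1), whose invariance is reproved here. For the Poincaré sphere its value is $2+\frac74$, in place of the tabulated $2-\frac74$.

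The obstacle to a Floer theory is that a reducible flow line can have negative normal index. It then cannot be perturbed away, and it enters the compactifications of the low dimensional moduli spaces. Our remedy is to use a *large* perturbation to impose

$$n(\alpha)=\Big\lfloor \frac{g(\alpha)+c}{4}\Big\rfloor\qquad\text{for all }\alpha,$$

where $c$ is an integer, the *level*. Since $n$ is now a nondecreasing function of $g$, counting indices shows that the irreducibles form a chain complex. Its homology still depends on the perturbation. However, the image of the homology at level $c+1$ in that at level $c$ does not. An exact triangle then shows that the dependence is measured precisely by the numbers $b_p$ with $p\equiv 3-c$ mod 4. Adjoining that many reducible generators gives an invariant group $HF_c(X)$, and we set

$$HF_{SU(3)}(X)=\bigoplus_{c=-3}^{0}\big(HF_c(X)\oplus HF_{c+1}(X)\big). \tag{1.2}$$

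The fractions $\frac14$ and $\frac58$ in (1.1) arise from averaging over these eight summands. No obstructed gluing is needed, and no transversality normal to a reducible flow line.

In §2 we review the analysis that we use. The large perturbations are constructed in §3, and the complexes and the exact triangle in §4. The invariant and its properties are in §5. In §6 we calculate it for the Poincaré sphere.

## 2. Review of the perturbed Chern-Simons flow

All vector spaces and counts are over $\mathbb Z/2$, except for Euler characteristics and the sums that enter them.

Let $\mathcal A$ be the space of connections on $X\times SU(3)$, let $\mathcal G$ be the gauge group, and let $\mathcal G_0$ be its identity component. The Chern-Simons functional $cs$ is real valued on the infinite cyclic cover $\mathcal A/\mathcal G_0$ of $\mathcal A/\mathcal G$. Critical *points* are taken in the cover, and critical *orbits* in $\mathcal A/\mathcal G$.

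A connection is of one of three types. It is *irreducible* if its stabilizer is $\mathbb Z/3$. It is *reducible* if its stabilizer is $U(1)$; it is then an irreducible $U(2)$-connection plus a line, and $su(3)$ splits as $s(u(1)\times u(2))\oplus\mathbb C^2$. Otherwise it is *abelian*. We write $r(A)$ for the dimension of the stabilizer and $\theta$ for the trivial connection.

We use the perturbations of [KM, §3]. Take immersions $\gamma_1,\dots,\gamma_l:S^1\times D^2\to X$ which agree near $\{1\}\times D^2$, a bump form $\mu$ on $D^2$ of integral 1, and a smooth conjugation invariant function $f$ on $SU(3)^l$. Put

$$q(A)=\int_{D^2}f(\mathrm{hol}_z(A))\,\mu, \tag{2.1}$$

where $\mathrm{hol}_z(A)$ is the tuple of holonomies around the loops $\gamma_j(S^1\times z)$. A perturbation $h$ is a series of such functions, convergent in the norm of [KM]. The perturbations of [BH] and [CLM] are the case $l=1$. Let $\mathcal P_0$ consist of the series in which every $f$ vanishes near the set $\Sigma$ of tuples with positive dimensional stabilizer.

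A *datum* $\pi$ is a metric on $X$ together with a perturbation $h$. We always require that $\theta$ be the only abelian critical orbit of $cs+h$, that it be nondegenerate, and that its Hessian have no spectral flow from $h=0$. Small perturbations satisfy this. Two data have the same *reducible part* if their metrics agree and their perturbations agree on reducible connections. The requirement just made depends only on the reducible part.

Let $SF$ be the spectral flow of the extended Hessian of $cs+h$, starting from $\theta$ and $h=0$, with the $(-\epsilon,-\epsilon)$ convention. On $\mathbb C^2$ it counts complex dimensions. For nondegenerate critical points $x$, and reducible ones $\alpha$, put

$$\begin{aligned} i(x)&=-SF(\theta,x;su(3))-8+r(x),\\ g(\alpha)&=-SF(\theta,\alpha;s(u(1)\times u(2)))-3,\\ n(\alpha)&=-SF(\theta,\alpha;\mathbb C^2)-2. \end{aligned}\tag{2.2}$$

These are the Morse indices, relative to $\theta$, on the Coulomb slice and on its tangential and normal parts. Thus $i(\alpha)=g(\alpha)+2n(\alpha)$. The generator of the deck group raises $cs$ by 1 and $(i,g,n)$ by $(12,8,2)$. The translates of $\theta$ are denoted $\theta_m$, with $i(\theta_m)=12m$ and $g(\theta_m)=8m$.

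A *trajectory* is a nonconstant downward gradient line of $cs+h$ joining critical points. It is a perturbed instanton on $\mathbb R\times X$. A *continuation equation* from $\pi$ to $\pi'$ is the gradient equation for a path of metrics and perturbations equal to $\pi$ for $t\ll0$ and to $\pi'$ for $t\gg0$. It is *stationary* if the reducible part does not vary along the path.

A continuation equation, or a one-parameter family of them, is *regular* if its irreducible solutions are cut out transversely, and its reducible solutions are cut out transversely *among $S(U(1)\times U(2))$-connections*. A datum is regular if its critical points are nondegenerate and its trajectories satisfy the same two conditions.

We rely on the following standard facts. See [D, Chapters 3–5] for the index theory, decay and gluing, including the case of limits with stabilizers. See [KM, §3] and [K] for perturbations and compactness in higher rank, and [T], [BH] for (f).

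**Proposition 2.3.**

*(a) A solution has the same type on every time slice, and its stabilizer is contained in those of its limits. An abelian solution runs from some $\theta_m$ to the same $\theta_m$. In particular there are no abelian trajectories.*

*(b) The irreducible solutions from $x$ to $y$ have formal dimension $i(x)-i(y)-r(x)$. Inside the reducible stratum the formal dimension is $g(x)-g(y)$ if $x$ is reducible, and $g(x)-g(y)-3$ if $x$ is abelian. If $x$ and $y$ are reducible, the normal operator along a reducible solution has complex index $n(x)-n(y)$.*

*(c) Transversality inside the reducible stratum is achieved by a small generic perturbation. Once the reducible critical points are nondegenerate, transversality of the irreducible critical points and solutions is achieved by adding a small generic element of $\mathcal P_0$. For continuation equations these changes may be taken compactly supported in $t$, and zero at regular endpoints of a family.*

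*(d) A sequence of solutions from $x$ to $y$ has a subsequence converging, away from finitely many bubbles, to a chain of solutions ("pieces") joined at critical orbits ("break points"). For a continuation problem one piece solves the continuation equation. All other pieces are trajectories of the data at the ends. The drops in $i$ along the pieces add up to $i(x)-i(y)-12\beta$, where $\beta\ge0$ is the charge lost in bubbles.*

*(e) Two isolated, transverse, irreducible solutions which meet at an irreducible critical point can be glued, and in exactly one way.*

*(f) The sum $\sum_B(-1)^{i(B)}$ over irreducible critical orbits has the same value at two regular data joined by a path along which the reducible critical points and $\theta$ stay nondegenerate.*

The first part of (a) is unique continuation. The second holds because $H^2(X;\mathbb Z)=0$ and the maps from $X$ to a torus form a connected group.

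As for (c), the usual proof uses only functions $f$ supported near the holonomy of one time slice of the solution in question. If that slice is irreducible, such an $f$ gives an element of $\mathcal P_0$. If it is reducible, an invariant function on $U(2)^l$ supported near its holonomy extends to $SU(3)^l$ by the slice theorem. Normal nondegeneracy of the reducible critical points will follow from Lemma 3.1(a).

Finally, $FC_*$ is generated by the reducible critical orbits, and $d$ counts reducible trajectories along which $g$ drops by one. This is Floer's complex with $U(2)$ in place of $SU(2)$. Its homology is $I_*(X;\mathbb Z/2)$, up to the convention for degrees [CLM, §3].

## 3. Normal spectral flow via large perturbations

Fix a reducible part whose reducible critical points are nondegenerate inside their stratum. For such a point $\alpha$, let $N_\alpha$ be the Hilbert space of $d_\alpha^*$-closed, $\mathbb C^2$-valued $L^2$ one-forms. Let $H_\alpha$ be the Hessian of $cs+h$ on $N_\alpha$.

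Let $\mathcal P_\alpha$ be the span of those functions (2.1) which have $f|_\Sigma=0$ and vanish near $\theta$ and near the other reducible critical orbits. Adding an element of $\mathcal P_\alpha$ changes neither the reducible part nor the Hessians at these other orbits.

**Lemma 3.1.** *(a) Let $V\subset N_\alpha$ be a finite dimensional complex subspace of smooth forms. Every Hermitian form on $V$ is the restriction of $\mathrm{Hess}\,q$ for some $q\in\mathcal P_\alpha$. There is also a $q\in\mathcal P_\alpha$, given by a single $f\ge0$, whose Hessian is positive definite on $V$.*

*(b) If $H_\alpha$ is invertible, then $n(\alpha)$ can be increased, and can be decreased, by adding an element of $\mathcal P_\alpha$.*

*Proof.* (a) Holonomies separate gauge orbits. Moreover, a smooth one-form which changes all holonomies by a single infinitesimal conjugation has the form $d_\alpha\xi$. So there are loops $\ell_1,\dots,\ell_l$ at a point $x_0$ such that:

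* the holonomy tuple $\tau$ of $\alpha$ has stabilizer $U(1)$, and is not conjugate to the tuple of any other reducible critical orbit;
* the derivative of holonomy injects $V$ into the normal space $(\mathbb C^2)^l/\mathbb C^2$ of $\Sigma$ at $\tau$.

Here $\Sigma$ is a manifold near $\tau$, and we have divided by the infinitesimal conjugations. By the slice theorem, any Hermitian form on this normal space is the Hessian at $\tau$ of an invariant function $f$ which vanishes on $\Sigma$ and is supported near the orbit of $\tau$. If the form is positive definite we may take $f\ge0$.

Since $f$ and $df$ vanish on $\Sigma$, the Hessian of (2.1) at $\alpha$ is the average over $z$ of the pullbacks of $\mathrm{Hess}\,f$. As the tubes shrink to the loops, its restriction to $V$ tends to the pullback of the given form. So the realizable forms on $V$ are a dense linear subspace of all Hermitian forms, hence are all of them. The last assertion follows as well.

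(b) Write $H=H_\alpha$. For $w\in N_\alpha$, the operator $H-s\langle\cdot,w\rangle w$ is singular only when $s\langle H^{-1}w,w\rangle=1$. Its Morse index increases by one as $s$ passes this value. By monotonicity of the index, it therefore suffices to find, for each choice of sign, a $w$ with $\pm\langle H^{-1}w,w\rangle>0$ and a $q\in\mathcal P_\alpha$ with

$$\mathrm{Hess}\,q(u,u)\ge|\langle u,w\rangle|^2\quad\text{for all }u\in N_\alpha .$$

Adding a large multiple of $\mp q$ then changes $n(\alpha)$ in the required direction.

As a form on all $\mathbb C^2$-valued one-forms, $H$ annihilates the image of $d_\alpha$. It equals $\kappa\langle *d_\alpha u,u\rangle$ plus a form bounded in $L^2$, where $\kappa\neq0$ is a real constant.

Choose a solid torus $\gamma:S^1\times D^2\to\mathbb R^3$ whose circles $\gamma(S^1\times z)$ have pairwise linking number $+1$, or $-1$, as we please. The form $\mu$ defines a closed 2-form on $\mathbb R^3$ supported in this torus. It has a compactly supported primitive $u^0$, and $\int u^0\wedge du^0=\pm1$ according to the linking number.

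Shrink this picture by a factor $\rho$ into a geodesic ball about $x_0$. Trivialize the $\mathbb C^2$-bundle there by radial parallel transport, and tensor $u^0$ with a constant unit vector $v$. We obtain a solid torus $\gamma_\rho$ and a form $u_\rho$ with $\|u_\rho\|_{L^2}=O(\rho^{1/2})$ and $\|du_\rho\|_{L^2}=O(\rho^{-1/2})$. Consequently, as $\rho\to0$,

$$H(u_\rho,u_\rho)\to\pm\kappa,\qquad \|Hu_\rho-\kappa*du_\rho\|_{L^2}\to0 .$$

Thicken the loops $\ell_j$ to tubes of radius comparable to $\rho$ which agree with $\gamma_\rho$ near its base disc. For $z\in D^2$, let $(c_0,\dots,c_l)\in(\mathbb C^2)^{l+1}$ be the variation in the direction $u$ of the holonomies around $\gamma_\rho,\ell_1,\dots,\ell_l$. We choose its sign so that $c_0$ is the integral of $u$ after parallel transport.

Parallel transport along $\gamma_\rho$ is $1+O(\rho^2)$. Hence an infinitesimal conjugation by $\xi\in\mathbb C^2$ has $|c_0|=O(\rho^2)|\xi|$, while $|(c_1,\dots,c_l)|$ is bounded below by a fixed multiple of $|\xi|$. So there are linear functionals

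$$\lambda_z=\langle c_0,v\rangle+O(\rho^2)\,|(c_1,\dots,c_l)|,$$

smooth in $z$, which vanish on the infinitesimal conjugations. Define $w_\rho$ by $\langle u,w_\rho\rangle=\int_{D^2}\lambda_z\,\mu$. This functional vanishes on the image of $d_\alpha$, so $w_\rho\in N_\alpha$.

The average of $\langle c_0,v\rangle$ is $\langle u,*du_\rho\rangle+O(\rho^{3/2})\|u\|_{L^2}$. For $j\ge 1$, the average of $|c_j|$ is $O(\rho^{-1})\|u\|_{L^2}$. Therefore $\kappa w_\rho=Hu_\rho+e_\rho$ with $\|e_\rho\|_{L^2}\to0$, and

$$\kappa^2\langle H^{-1}w_\rho,w_\rho\rangle=H(u_\rho,u_\rho)+2\,\mathrm{Re}\langle u_\rho,e_\rho\rangle+\langle H^{-1}e_\rho,e_\rho\rangle\longrightarrow\pm\kappa .$$

Fix $\rho$ small. Take $f\ge0$ as in (a), with positive definite normal Hessian near the tuple $(1,\tau)$. Since $\lambda_z$ is a functional on the normal space of $\Sigma$, this Hessian dominates a positive multiple of $|\lambda_z|^2$. By the Cauchy-Schwarz inequality, a multiple of the resulting $q$ has the required property. ∎

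The next lemma is the bifurcation model of [BH]. We record it in order to fix the index of the new critical point.

**Lemma 3.2.** *Let $h_s$ be a smooth path of perturbations with fixed reducible part, and let $Q$ be a set of reducible critical orbits. Suppose that for each $b\in Q$ one simple complex eigenvalue of $H_b$ passes through zero at $s=0$, with negative derivative, and that no other normal eigenvalue vanishes. After adding to the path a fixed perturbation, which changes neither the reducible part nor any $H_\alpha$, the following hold.*

*The critical orbits of $h_0$ are isolated, and the irreducible ones $B_1,\dots,B_m$ are nondegenerate. For small $s>0$, the irreducible critical orbits of $h_{-s}$ are the continuations of the $B_j$. Those of $h_s$ are the continuations of the $B_j$ together with one more near each $b\in Q$. The latter is nondegenerate of index $g(b)+2n_-(b)$, where $n_-(b)$ is the normal index for $h_{-s}$.*

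*Proof.* The Lyapunov-Schmidt reduction at $b$ is a circle invariant function on the kernel $\mathbb C$ of $H_b$. Up to a constant, it is

$$(-\lambda s+O(s^2))|z|^2+(a+O(s))|z|^4+O(|z|^6),\qquad\lambda>0.$$

Take $f\ge0$ as in Lemma 3.1(a), with $V$ the kernel. The function (2.1) defined by $f^2$ vanishes to fourth order at $b$ and has a positive quartic term along $V$. Adding a large multiple of it makes $a>0$.

Then $b$ is an isolated critical point of $h_0$. So the irreducible critical set is compact, and an element of $\mathcal P_0$ makes it nondegenerate. The reduced function has no small critical circle for $s\le0$, and it has one, a nondegenerate minimum, for $s>0$. The directions complementary to the kernel contribute $g(b)+2n_-(b)$ to the index. ∎

**Proposition 3.3.** *Let $\pi$ be regular, and let $\alpha_1,\dots,\alpha_k$ be lifts of its reducible critical orbits.*

*(a) Any $k$ integers occur as $n(\alpha_1),\dots,n(\alpha_k)$ for some regular datum with the same reducible part as $\pi$.*

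*(b) The integer $\sum_B(-1)^{i(B)}-\sum_j(-1)^{g(\alpha_j)}n(\alpha_j)$ is the same for all regular data with this reducible part.*

*Proof.* Hermitian forms of corank $j$ have codimension $j^2$. So by Lemma 3.1(a) and Sard's theorem, a path with fixed reducible part can be moved slightly, using the spaces $\mathcal P_\alpha$, until its normal eigenvalues cross zero simply, transversely and one at a time.

By Lemma 3.1(b), each $n(\alpha_j)$ can be made arbitrarily large or small without affecting the others. Along a path as above it takes every intermediate value. With Proposition 2.3(c), this gives (a).

Between crossings both sums in (b) are constant, by Proposition 2.3(f). At a crossing where $n(\alpha_j)$ increases by one, both sums increase by $(-1)^{g(\alpha_j)}$, by Lemma 3.2. This gives (b). ∎

## 4. Floer complexes via monotone weights

A *weight* is a nondecreasing function $\nu:\mathbb Z\to\mathbb Z$ with

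$$\nu(k+8)=\nu(k)+2,\qquad \nu(0)\ge-1,\qquad\nu(-3)\le0 .$$

A regular datum *has weight* $\nu$ if $n(\alpha)=\nu(g(\alpha))$ for every reducible critical point $\alpha$. By Proposition 3.3, the reducible part of any regular datum is also the reducible part of data of every weight. The main examples are

$$\nu_c(k)=\Big\lfloor\frac{k+c}4\Big\rfloor,\qquad-4\le c\le2 .$$

We consider four kinds of regular problems, each running from a datum of weight $\nu$ to one of weight $\nu'$. To each we attach two integers $e\le e'$.

| | Problem | Hypothesis | $e$ | $e'$ |
|---|---|---|---|---|
| (T) | trajectories of one datum | $\nu'=\nu$ | $1$ | $1$ |
| (A) | a continuation equation | $\nu\ge\nu'$ | $0$ | $0$ |
| (B) | a one-parameter family of them | $\nu(k-1)\ge\nu'(k)$ for all $k$ | $-1$ | $-1$ |
| (C) | a one-parameter family of stationary ones | $\nu\ge\nu'$ | $-1$ | $0$ |

By regularity, an irreducible solution has formal dimension at least $e$. A reducible one has formal dimension at least $e'$ inside its stratum. In case (C) this is because a reducible solution is a constant or a trajectory. In every case the hypothesis gives

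$$\nu(k)\ge\nu'(l)\quad\text{whenever}\quad k-l\ge e'. \tag{4.1}$$

Put $\bar\imath(x)=i(x)$, except that $\bar\imath(\theta_m)=12m-2$. The *excess* of a solution from $x$ to $y$ is

$$\varepsilon=\bar\imath(x)-\bar\imath(y)-e .$$

Irreducible critical points are called *good sources* and *good targets*. In cases (T) and (A) we also admit some reducibles. A reducible point with $g=k$ is a good source if $\nu(k)>\nu(k-1)$, and a good target if $\nu'(k+1)>\nu'(k)$. In case (A) we require in addition, for both notions, that $\nu(k)>\nu'(k)$.

**Lemma 4.2.** *(a) Every solution has $\varepsilon\ge0$.*

*(b) We have $\varepsilon\ge1$ for an irreducible solution starting at a reducible point, and for any non-abelian solution starting at some $\theta_m$.*

*(c) We have $\varepsilon\ge2$ for a reducible solution starting at a good source, and for a reducible solution from a reducible point to a good target.*

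*Proof.* An abelian solution has $\varepsilon=-e\ge0$. An irreducible solution has $i(x)-i(y)-e\ge r(x)$. So its excess is at least $0$, $1$ or $6$ according as $x$ is irreducible, reducible or abelian.

Now take a reducible solution. Write $g$ and $g'$ for the tangential indices of its limits, and translate so that an abelian limit is $\theta_0$. Using $\nu'(0)\ge-1$ and $\nu(-3)\le0$, we have

$$\begin{aligned} \alpha\to\alpha':&\quad \varepsilon=(g-g'-e)+2\big(\nu(g)-\nu'(g')\big),\\ \alpha\to\theta_0:&\quad \varepsilon\ge(g-e)+2\big(\nu(g)-\nu'(0)\big),\\ \theta_0\to\alpha':&\quad \varepsilon\ge1+(-3-g'-e)+2\big(\nu(-3)-\nu'(g')\big). \end{aligned}$$

In each line the first bracket is at least $e'-e\ge0$, by Proposition 2.3(b). The second is then nonnegative by (4.1). In the first two lines it is positive under the hypotheses of (c).

Finally, a reducible solution from $\theta_m$ to $\theta_0$ has $8m-3\ge-1$. So $m\ge1$ and $\varepsilon\ge11$. ∎

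Let $M(x,y)$ be the space of irreducible solutions from $x$ to $y$, divided by translation in case (T). It is a manifold of dimension

$$D=i(x)-i(y)-r(x)-e. \tag{4.3}$$

**Lemma 4.4.** *Let $x$ be a good source and $y$ a good target. If $D=0$, then $M(x,y)$ is finite. If $D=1$, then the following add up to zero mod 2:*

1. *the number of pairs of isolated irreducible solutions from $x$ to $y$, broken once at an irreducible critical point;*
2. *in cases (B) and (C), the number of solutions over the two endpoints of the family;*
3. *if $x$ and $y$ are both reducible, the number of reducible solutions from $x$ to $y$, modulo translation in case (T).*

*Proof.* Consider a limit as in Proposition 2.3(d), with $k$ break points and lost charge $\beta$. If it has no pieces, then $\beta\ge1$ and $D\ge10$. Otherwise, adding up the drops in $\bar\imath$ gives

$$D=k+\sum\varepsilon-r(x)+12\beta ,$$

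where each piece has the excess appropriate to its own equation. All excesses are nonnegative. The first piece has $\varepsilon\ge r(x)$, by Lemma 4.2(b),(c).

Suppose some break point is not irreducible, and consider the piece leaving the last such point. It ends at an irreducible point or at $y$, so it has $\varepsilon\ge1$, again by Lemma 4.2(b),(c). It is not the first piece, so $D\ge k+1\ge2$.

Thus for $D\le1$ there are no bubbles, there are at most $D$ break points, and these are irreducible. A once broken limit has two irreducible isolated pieces. By Proposition 2.3(e) it accounts for one end of $M(x,y)$.

An unbroken limit outside $M(x,y)$ is a reducible solution, and then $x$ and $y$ are reducible. Here $D=\varepsilon-1$ and $\varepsilon\ge2$. This excludes $D=0$. For $D=1$, the first formula in the proof of Lemma 4.2 forces $g(x)-g(y)=e$ and $n(x)-n(y)=1$. So these reducible solutions are isolated and transverse in their stratum, and are finite in number.

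Near each of them the moduli space has a Kuranishi model $\psi^{-1}(0)/S^1$, where $\psi:\mathbb C^{m+1}\to\mathbb C^m$ commutes with scalar multiplication by $S^1$ and is transverse to zero away from the origin. Remove from $M(x,y)$ the part inside a small generic sphere. The boundary so created is the zero set of a transverse section of $\mathcal O(1)^{\oplus m}$ over $\mathbb{CP}^m$. It has an odd number of points. The lemma follows by counting the ends and boundary points of a 1-manifold. ∎

For a datum $\pi$ of weight $\nu$, let $C(\pi)$ be the vector space spanned by the irreducible critical orbits, graded by $i$ mod 12. Let $\partial$ count the zero dimensional spaces $M(B,B')$ of type (T).

**Proposition 4.5.** *(a) $\partial^2=0$. We denote the homology by $I(\pi)$.*

*(b) A problem of type (A) from $\pi$ to $\pi'$ defines a chain map $\Phi$ of degree zero, and so a "continuation map" $I(\pi)\to I(\pi')$. The constant path gives the identity. A composite of continuation maps is a continuation map, and is stationary if both factors are.*

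*(c) If $\nu(k-1)\ge\nu'(k)$ for all $k$, then all continuation maps $I(\pi)\to I(\pi')$ are equal. If only $\nu\ge\nu'$, then all stationary ones are equal.*

*Proof.* Apply Lemma 4.4 with $x$ and $y$ irreducible. Type (T) gives (a), and type (A) gives the chain map. Any two paths are homotopic, through stationary paths if both are stationary. So types (B) and (C) give the chain homotopies needed for (c).

For the composite, concatenate two paths with a neck of length $T$, and consider solutions between irreducibles of equal index as $T\to\infty$. A limit has two continuation pieces and $k$ trajectories, with $0=k+\sum\varepsilon+12\beta$. So $k=\beta=0$ and both excesses vanish. By Lemma 4.2(b), the middle critical point is irreducible. By gluing, for large $T$ the count is the matrix entry of the composite. The same argument applies if the concatenated equation is made regular by a perturbation which is sufficiently small for each $T$. ∎

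In particular, up to canonical isomorphism $I(\pi)$ depends only on the weight and the reducible part. For a fixed reducible part and $\nu\ge\nu'$, stationary continuation gives a canonical map $\iota$ between the corresponding groups.

We now compare adjacent weights. Suppose that $\nu_+-\nu$ is the indicator function of a set $S\subset\mathbb Z$ containing no two consecutive integers. For $k\in S$ we then have $\nu_+(k)>\nu_+(k-1)$ and $\nu(k+1)>\nu(k)$.

Let $\pi_+$ and $\pi$ have weights $\nu_+$ and $\nu$, and the same reducible part. Let $Q\subset FC_*$ be spanned by the orbits with $g\in S$, and grade $Q$ by the index $i$ for $\pi$. These orbits are good sources for $\pi_+$ and good targets for $\pi$. Counting zero dimensional spaces of trajectories into and out of them defines

$$\delta:C(\pi)\to Q,\qquad\delta':Q\to C(\pi_+), \tag{4.6}$$

of degrees $-1$ and $0$. By Lemma 4.4, $\delta\partial=0$ and $\partial\delta'=0$. We use the same letters for the maps on homology.

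**Theorem 4.7.** *The following triangle is exact:*

$$\cdots\longrightarrow I(\pi_+)\xrightarrow{\ \iota\ }I(\pi)\xrightarrow{\ \delta\ }Q\xrightarrow{\ \delta'\ }I(\pi_+)\longrightarrow\cdots$$

*Proof.* Choose a stationary problem of type (A) from $\pi_+$ to $\pi$, with chain map $\Phi$. The generators of $Q$ are good sources and good targets for it. So its isolated solutions also define maps $U:C(\pi_+)\to Q$ and $V:Q\to C(\pi)$. Lemma 4.4 gives

$$\delta\Phi=U\partial,\qquad\Phi\delta'=\partial V,\qquad U\delta'+\delta V=\mathrm{id}_Q .$$

The right side of the last equation counts the reducible solutions along which $g$ does not drop. For a stationary equation these are the constants.

On homology, the first two equations give $\delta\iota=0$ and $\iota\delta'=0$. If $x\in Q$ and $\delta'x=\partial y$, then $\Phi y+Vx$ is a cycle and $x=\delta(\Phi y+Vx)$. So $\ker\delta'\subset\operatorname{im}\delta$ on homology. Therefore

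$$\dim Q=\dim\ker\delta'+\operatorname{rank}\delta'\le\operatorname{rank}\delta+\operatorname{rank}\delta'\le\dim\operatorname{coker}\iota+\dim\ker\iota .$$

If we show that

$$\dim\operatorname{coker}\iota+\dim\ker\iota\le\dim Q, \tag{4.8}$$

then equality holds throughout, and all three inclusions are equalities. This is exactness.

Because $\iota$ is canonical, it suffices to prove (4.8) for one convenient pair $\pi_+,\pi$ with the given reducible part. The proof of Proposition 3.3 gives, for each generator $b$ of $Q$, a path in $\mathcal P_b$ along which $n(b)$ crosses from $\nu(g(b))$ to $\nu_+(g(b))$. These paths do not interfere with each other, so we can make all the crossings occur at $s=0$. We obtain a path $h_s$ as in Lemma 3.2.

For small $s>0$, let $\pi_+$ and $\pi$ be given by $h_s$ and $h_{-s}$, and join them along this path during a fixed time interval. Achieve regularity by elements of $\mathcal P_0$ tending to zero so fast, as $s\to0$, that the description in Lemma 3.2 persists. Then $\dim C(\pi)=m$ and $\dim C(\pi_+)=m+\dim Q$.

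We claim that $\Phi$ is onto for small $s$. Put $L(B_j)=(cs+h_0)(B_j)-i(B_j)/12$, which does not depend on the lift. A solution counted in the matrix entry of $\Phi$ from $B_j$ to $B_k$ has energy $L(B_j)-L(B_k)+o(1)$.

If $L(B_j)\le L(B_k)$, this energy tends to zero. There is then no bubbling, and by compactness every time slice of the solution is close to a critical point of $h_0$. These points are isolated, so the solution stays near one of them, and $j=k$. Near the nondegenerate constant solution at $B_j$ there is exactly one solution, by the implicit function theorem. So the $m\times m$ block of $\Phi$ indexed by the $B_j$ is triangular with ones on the diagonal. This proves the claim.

The kernel of $\Phi$ is thus a complex of dimension $\dim Q$. Its homology has dimension $\dim\operatorname{coker}\iota+\dim\ker\iota$, and (4.8) follows. ∎

## 5. Definition and properties of $HF_{SU(3)}(X)$

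Fix the reducible part of a regular datum. For $-4\le c\le2$, choose a datum of weight $\nu_c$ with this reducible part, and write $C_c$ and $I_c$ for its complex and homology. Let $Q_c$ be the sum of the two groups $FC_p$ with $p\equiv3-c$ mod 4. Thus $d$ maps $Q_{c-1}$ to $Q_c$.

Since $\nu_{c+1}-\nu_c$ is the indicator function of $\{k\equiv3-c \bmod 4\}$, Theorem 4.7 gives exact triangles

$$\cdots\to I_{c+1}\xrightarrow{\ \iota\ }I_c\xrightarrow{\ \delta_c\ }Q_c\xrightarrow{\ \delta'_{c+1}\ }I_{c+1}\to\cdots\qquad(-4\le c\le1).$$

Now let $-3\le c\le1$. At level $c$, a generator $a$ of $Q_{c-1}$ is a good source, and a generator $b$ of $Q_c$ is a good target. Moreover $i(a)-i(b)=3$ exactly when $g(a)-g(b)=1$. Applying Lemma 4.4 to $M(a,b)$ gives

$$\delta_c\,\delta'_c=d:Q_{c-1}\to Q_c . \tag{5.1}$$

Choose a graded complement $P$ to $\ker d$ in $Q_{c-1}$. Define

$$CF_c=C_c\oplus P,\qquad (x,y)\longmapsto(\partial x+\delta'_cy,\,0).$$

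Here the elements of $P$ are placed in degree $i-1$, with $i$ computed at level $c$, so that the differential has degree $-1$. Let $HF_c(X)$ be the homology of this complex, and define $HF_{SU(3)}(X)$ by (1.2).

**Theorem 5.2.** *For $-3\le c\le1$, the $\mathbb Z/12$-graded vector space $HF_c(X)$ is independent, up to isomorphism, of the metric, the perturbations and $P$. More precisely, there is an exact sequence*

$$0\to D_c\to HF_c(X)\to R_c\to0,\qquad D_c=\iota(I_{c+1}),\quad R_c=D_{c-1}/\iota(D_c), \tag{5.3}$$

*and $D_c$ and $R_c$ are invariants of $X$ up to canonical isomorphism.*

*Proof.* By (5.1), $\delta'_c$ maps $P$ injectively into $I_c$, and its image meets $\ker\delta_c$ only in zero. Hence $HF_c=I_c/\delta'_c(P)$.

By exactness $\ker\delta_c=D_c$, so $D_c$ injects into $HF_c$. Since $d(P)=d(Q_{c-1})$, equation (5.1) gives $D_c+\delta_c'(P)=D_c+\delta'_c(Q_{c-1})$. Also $\delta'_c(Q_{c-1})$ is the kernel of $\iota:I_c\to I_{c-1}$, whose image is $D_{c-1}$. The quotient of $HF_c$ by $D_c$ is therefore $D_{c-1}/\iota(D_c)$. This is (5.3).

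Now take a second reducible part, with groups $\tilde I_c$ and $\tilde D_c$. For each $c$ choose a continuation map $\phi_c:I_c\to\tilde I_c$. It may depend on the path. However, $\phi_c\iota$ and $\iota\phi_{c+1}$ are both continuation maps from weight $\nu_{c+1}$ to weight $\nu_c$, and

$$\nu_{c+1}(k-1)=\nu_c(k).$$

By Proposition 4.5(c) they are equal, and are independent of all paths.

Hence, for $-4\le c\le1$, the map $\phi_c$ carries $D_c$ to $\tilde D_c$. Its restriction to $D_c$ is independent of the path and commutes with $\iota$. By Proposition 4.5(b), these restrictions respect composition, and give the identity when the two reducible parts coincide. So they are canonical isomorphisms, and they induce canonical isomorphisms of the groups $R_c$. ∎

**Theorem 5.4.** *For every regular datum, the right side of (1.1) equals $\frac18\chi(HF_{SU(3)}(X))$.*

*Proof.* Construct the complexes from the reducible part of the given datum. By Proposition 3.3(b),

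$$\chi(C_c)=\sum_B(-1)^{i(B)}-\sum_\alpha(-1)^{g(\alpha)}\big[n(\alpha)-\nu_c(g(\alpha))\big],$$

where the right side is computed for the given datum. The part of $P$ in $FC_{p+1}$ has dimension $b_p$, and its degree in $CF_c$ has the parity of $p$. Hence

$$\chi(HF_c)=\chi(C_c)+\sum_{\substack{0\le p\le7\\ p\equiv3-c \bmod 4}}(-1)^pb_p .$$

Among the eight levels in (1.2), each residue mod 4 occurs twice. The identity $\sum_{j=0}^3\lfloor(k+j)/4\rfloor=k$ gives

$$\sum_{c=-3}^0\big(\nu_c(g)+\nu_{c+1}(g)\big)=(g-3)+(g-2)=2g-5 .$$

Adding up, we find

$$\chi(HF_{SU(3)}(X))=8\sum_B(-1)^{i(B)}-\sum_\alpha(-1)^{g(\alpha)}\big[8n(\alpha)-2g(\alpha)+5\big]+2\sum_p(-1)^pb_p .$$

This is eight times (1.1). ∎

**Proposition 5.5.** *The degree $m$ part of $HF_c(-X)$ is isomorphic to the dual of the degree $-m-8$ part of $HF_{-2-c}(X)$. The same relation holds between $HF_{SU(3)}(-X)$ and $HF_{SU(3)}(X)$.*

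*Proof.* Replace $(X,h)$ by $(-X,-h)$. This reverses all trajectories, and replaces $(i,g,n)$ by $(-i-8+r,\,-g-3,\,-n-2)$. We have

$$-\nu_c(g)-2=\nu_{-2-c}(-g-3),$$

so level $c$ becomes level $-2-c$. The complexes $C$ and $FC_*$ are replaced by their duals.

The group $HF_c$ is obtained from $I_c$ by removing, for each relevant $p$, a subspace of dimension $b_p$ in degree $i(a)-2=i(b)+1$. Here $g(a)=p+1$ and $g(b)=p$. The reversal interchanges the roles of $a$ and $b$, and sends this degree to $(-i(b)-7)-2=-(i(b)+1)-8$. This proves the first assertion. The list of levels in (1.2) is symmetric under $c\mapsto-2-c$, which gives the second. ∎

**Proposition 5.6.** *We have $\dim HF_{SU(3)}(X)\ge\dim I_*(X;\mathbb Z/2)$. If $\pi_1(X)$ has no nontrivial $SU(3)$-representation, then $HF_{SU(3)}(X)=0$.*

*Proof.* The exact triangle gives $\dim Q_c\le\dim I_c+\dim I_{c+1}$. Subtract from both sides the ranks of $d:Q_{c-1}\to Q_c$ and $d:Q_c\to Q_{c+1}$. The left side becomes the dimension of the homology of $FC_*$ in the degrees $p\equiv3-c$ mod 4. The right side becomes $\dim HF_c+\dim HF_{c+1}$. Summing over $-3\le c\le0$ gives the inequality.

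If there is no nontrivial representation, a small regular perturbation has $\theta$ as its only critical orbit. It then has every weight, and all the complexes are zero. ∎

For example, $HF_{SU(3)}$ is nonzero for $\pm1$-surgery on every nontrivial knot in $S^3$. Indeed $I_*$ is nonzero for these manifolds, by [KM2] and Floer's surgery triangle.

## 6. Calculation for the Poincaré sphere

Let $X=S^3/\Gamma$, where $\Gamma$ is the binary icosahedral group. Orient $X$ so that a $\Gamma$-invariant instanton on $\mathbb R^4$ is a trajectory from its limit at the origin to its limit at infinity.

**Theorem 6.1.** *The dimensions of the graded pieces of $HF_c(X)$ and $HF_{SU(3)}(X)$ are as follows, and are zero in all other degrees.*

| Degree mod 12 | 0 | 4 | 6 | 8 |
|---|---|---|---|---|
| $HF_c,\ c=-1,0,1$ | 1 | 1 | 0 | 1 |
| $HF_c,\ c=-3,-2$ | 2 | 1 | 1 | 1 |
| $HF_{SU(3)}$ | 11 | 8 | 3 | 8 |

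*Proof.* Since $\Gamma$ is finite, all flat connections are nondegenerate. There are two reducibles $\alpha,\beta$ and two irreducibles $B,B'$, given by the irreducible representations of $\Gamma$ of dimensions 2 and 3.

Their indices follow from the ADHM dimension formula [KN]. Let $w$ and $w_0$ be the multiplicity vectors of the representations at infinity and at the origin, and let $\mathbf C$ be the affine $E_8$ Cartan matrix. The framed moduli space labelled by a solution $v$ of $\mathbf Cv=w-w_0$ has dimension $2v\cdot(w+w_0)$. When the representation at infinity is trivial, this dimension is $i+8-r$ in rank 3, and $g+3$ in rank 2.

For $\alpha,\beta,B,B'$ there are solutions $v$ whose entries at the trivial representation and at the given one are $(1,0)$, $(2,0)$, $(2,0)$, $(3,1)$ respectively. This gives

$$(g,n)(\alpha)=(1,0),\qquad(g,n)(\beta)=(5,2),\qquad i(B)=4,\qquad i(B')=12 .$$

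A small regular perturbation therefore has the weight $\nu$ which equals $0$ on $[-3,1]$, $1$ on $[2,4]$ and $2$ on $[5,9]$. Its homology has one generator in each of the degrees 0 and 4. Also $d=0$, so $HF_c=I_c$.

The difference $\nu-\nu_2$ is the indicator function of $\{k\equiv5 \bmod 8\}$. In the corresponding triangle, $Q$ is spanned by $\beta$ in degree 7. The map $\delta'$ vanishes by parity, so $I_2$ has one generator in each of the degrees 0, 4, 8.

For $-4\le c\le1$ we have $Q_c=0$ unless $c=-2$. The space $Q_{-2}$ is spanned by $\alpha$ and $\beta$, in degrees $-1$ and $5$. Again $\delta'=0$, so passing from level $-1$ to level $-2$ adds generators in degrees 0 and 6. In (1.2), three summands have level at most $-2$ and five have level at least $-1$. ∎

The total dimension is $30=8\,(2+\frac74)$, in agreement with (1.1).

**Remark 6.2.** We have not treated integer coefficients, cobordism maps or surgery. It is natural to ask whether the groups $HF_c$ fit into a version of the surgery polygon of [CDX]. In view of the quadratic polynomials found in [CLM] for torus knots, we conjecture that for every nontrivial knot in $S^3$ the dimension of $HF_{SU(3)}$ of its $1/k$-surgery grows quadratically in $|k|$.
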